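\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ai}{\operatorname{Ai}}

\begin{document}
\title{Critical exponents and scaling limit for biased activated\\
random walks on $\Z^d$, with arbitrary sleeping rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Activated random walks are expected to obey power laws near their critical
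density. We determine the exponent with which the activity diverges as the
density increases to the critical value, for every nearest-neighbour walk with
non-zero drift on $\Z^d$ and every sleeping rate. It is $1$ for $d=1$, $1/3$ for
$d=2$ and $0$ for $d\ge3$. In dimensions one and two we also identify the
scaling limit. In the plane it is the stationary stochastic heat equation with
reflection, whose one-point law is given by the Airy function. For oriented
walks on $\Z^2$ we prove, in addition, the predicted avalanche exponents $7/4$
and $10/7$.

MSC 2020 \emph{subject classifications.} Primary 82C22; Secondary 60K35, 82C27,
60H15.
\end{abstract}

\section{Introduction}
Activated random walks (ARW) form a conservative particle system and are one of
the main mathematical models of self-organized criticality. Particles on $\Z^d$
are either active or sleeping. An active particle jumps at rate one, with a
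displacement drawn from a distribution $p$ on $\{\pm e_1,\dots,\pm e_d\}$. It
falls asleep at rate $\lambda\in(0,\infty)$ while no other particle shares its
site. A sleeping particle stays put until an active one lands on it and wakes
it. At time zero all particles are active, and their numbers $\eta(x)$ are
independent Poisson variables of mean $\mu$.

For a finite set $V$, let $M_V(x)$ be the number of jumps made from $x$ when the
dynamics are run in $V$ and particles are deleted as they leave. In the natural
coupling $M_V$ increases with $V$ to a limit $M$, the \emph{odometer}. There is
a critical density $\mu_c$ such that $M(0)$ is almost surely finite for
$\mu<\mu_c$ and almost surely infinite for $\mu>\mu_c$ \cite{RS,Rolla}.

Much work has gone into locating $\mu_c$. It is positive \cite{RS,SiT,ST}. It is
smaller than one for biased walks \cite{T16,RT} and for symmetric walks, by
\cite{T19} for $d\ge3$ and by \cite{HRR,AFG} for $d=1,2$. For the symmetric walk
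on $\Z$ it equals the stationary density of the driven model \cite{HJJ,Forien}.
The interest of the model, however, lies in the power laws predicted at and near
$\mu_c$ \cite{DRS}, and little is known about these. For totally asymmetric
walks on $\Z$, where $\mu_c$ and the stationary state are explicit, scaling
limits were found in \cite{CRS,CR}. For symmetric walks on $\Z$, avalanches are
heavy-tailed but the exponents are unknown \cite{JJM}. To our knowledge, no
critical exponent of ARW on $\Z^d$ has been determined for $d\ge2$.

Throughout the paper the walk is biased and genuinely $d$-dimensional. After a
symmetry of the lattice, this means that
\[
v:=p(e_1)-p(-e_1)>0,\qquad p(e_i)+p(-e_i)>0\quad\text{for all }i .
\]
Steps against the drift are allowed, and the drift may be arbitrarily small. Our
first theorem gives the exponent of the odometer in every dimension.

\begin{theorem}\label{thm:exp}
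For every such $p$ and every $\lambda\in(0,\infty)$, as $\mu\uparrow\mu_c$,
\[
\E M(0)=(\mu_c-\mu)^{-\gamma+o(1)},\qquad
\gamma=\begin{cases}1&\text{if }d=1,\\ 1/3&\text{if }d=2,\\
0&\text{if }d\ge3.\end{cases}
\]
\end{theorem}

For $d\le2$ we obtain the full near-critical limit. Write $x=(x_1,x')$ with
$x'\in\Z^{d-1}$, and put $\beta=v^{-1}\sum_zp(z)z'$ and
$\tilde x=x'-\beta x_1$. Thus $\tilde x$ is the displacement from the line of
the drift. For $d=2$ let $D=\sum_zp(z)\tilde z^2>0$. Let $\mathcal W$ be a white
noise on $\mathbb R^2$, let $g_t$ be the centred Gaussian density of variance
$t$, with $g_t=0$ for $t\le0$, and define
\[
\cX(t,y)=\int\big(g_{t-r}(y-z)-g_{-r}(z)\big)\,\mathcal W(dr,dz).
\]
Then set
\begin{equation}\label{eq:U}
\cU(t,y)=\sup_\tau\mathbf E\big[\cX(t,y)-\cX(t-\tau,y+\mathcal B_\tau)-\tau\big].
\end{equation}
Here $\cX$ is held fixed, $\mathbf E$ averages over a standard Brownian motion
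$\mathcal B$, and $\tau$ ranges over its bounded stopping times. The field $\cU$
is the stationary solution of
$\partial_tu=\frac12\partial_y^2u-1+\dot{\mathcal W}$ reflected at zero; see
Section~\ref{sec:airy}. For $d=1$ we drop $y$ and $\mathcal B$ and let $\cX$ be
a two-sided Brownian motion.

\begin{theorem}\label{thm:limit}
Let $d\in\{1,2\}$. There is a constant $\sigma^2\in[\mu_c,\infty)$ with the
following property. Put $\eps=\mu_c-\mu$ and
\[
T=\sigma^2\eps^{-2}\quad(d=1),\qquad
T=(v\sigma^4/D)^{1/3}\eps^{-4/3},\quad L=(DT/v)^{1/2}\quad(d=2).
\]
If $x^1,\dots,x^r$ are sites with $(x^i_1/T,\tilde x^i/L)\to(t_i,y_i)$ as
$\eps\downarrow0$, then
\[
\frac{v}{\eps T}\big(M(x^i)\big)_{i\le r}\longrightarrow
\big(\cU(t_i,y_i)\big)_{i\le r}
\]
in distribution, together with all moments. For $d=1$, $\cU(0)$ is exponential
with mean $1/2$. For $d=2$, the variable $4^{1/3}\cU(0,0)$ has density
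\[
\Ai(u-\omega)^2/\Ai'(-\omega)^2,\qquad u>0,
\]
where $-\omega$ is the largest zero of the Airy function.
\end{theorem}

In the plane, then, $\E M(0)\sim c\,(\mu_c-\mu)^{-1/3}$, and the correlation
lengths diverge with exponent $4/3$ along the drift and $2/3$ across it. The
limit is the same for all $p$ and $\lambda$. The density above is the one-point
law of the Ferrari--Spohn diffusion \cite{FS}.

A second family of exponents describes avalanches. Suppose that $d=2$ and
$p(e_1)+p(e_2)=1$. In the stationary state of the driven model, each site then
holds a sleeping particle independently with probability $\lambda/(1+\lambda)$.
Add one active particle at the origin to this state. Let $\mathcal D$ be the
largest value of $x_1+x_2$ reached by an active particle, and let $\mathcal N$
be the total number of jumps.

\begin{theorem}\label{thm:av}
In this setting there are $c,C\in(0,\infty)$ such that, for all $n\ge2$,
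\[
\frac{c\,n^{-3/4}}{\sqrt{\log n}}\le\Pp(\mathcal D\ge n)\le Cn^{-3/4},\qquad
\frac{c\,n^{-3/7}}{\sqrt{\log n}}\le\Pp(\mathcal N\ge n)\le Cn^{-3/7}.
\]
\end{theorem}

These are the exponents $7/4$ and $10/7$ predicted for directed stochastic
sandpiles by Paczuski and Bassler \cite{PB} and by Kloster, Maslov and Tang
\cite{KMT}. The idea that a stochastic heat equation governs such models comes
from those papers.

Our methods need the drift. They say nothing about symmetric walks, whose
exponents are expected to be different. We do not obtain a limit law for
$d\ge3$, and we prove the avalanche exponents only for oriented walks.

\paragraph{Description of the proofs}
By conservation of mass, the odometer is close to the Green potential of
$\eta-S$, where $S$ is the final configuration. In a region where every site is
visited, $S$ is a sample of the stationary state and is independent of $\eta$.
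Where the odometer vanishes, its positivity acts as a reflection. The difficulty
is that the stationary state is in general not explicit, and no mixing property
along the drift is available for it.

We avoid describing this state. Instead we switch off sleeping on thin
\emph{buffers} transverse to the drift. By the least action principle, this has
no more effect than adding one particle to each buffer site. Since particles do
not cross a buffer backwards, the pieces between buffers become independent.
Repeating the operation on all scales shows that the stationary state has a
limiting density and variance, and that its potential fluctuates no more than
that of independent variables.

The same buffers reduce the near-critical model to a reflected linear recursion
with independent noises, which is solved by optimal stopping. A representation
of this kind is exact for the divisible sandpile \cite{BPS}. The closest use of
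a cut in ARW that we know of is Forien's superadditivity on the line
\cite{Forien}. Theorem~\ref{thm:av} has a separate proof by an energy estimate.

Section~\ref{sec:DF} contains the graphical representation and the basic
comparisons. The stationary state is studied in Section~\ref{sec:stat}.
Section~\ref{sec:exp} proves the upper bound in Theorem~\ref{thm:exp}, and
Section~\ref{sec:limit} proves Theorem~\ref{thm:limit}, which supplies the lower
bound. Section~\ref{sec:av} treats avalanches.

\section{Diaconis--Fulton representation and linearization}\label{sec:DF}

\textbf{Notation} The set $\{x_1=j\}$ is \emph{layer $j$}. Besides $\Z^d$ we use
the cylinder $\Z\times(\Z/W\Z)^{d-1}$, on which $\tilde x$ and lateral distances
are taken modulo $W$. For $d=1$ the cylinder is $\Z$ and all lateral conditions
are void. On the cylinder, $V_N=\{x_1\le N\}$ and $\Lambda_N=\{1\le x_1\le N\}$.

Our estimates involve a large parameter $N$. They are uniform over widths
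$N^{3/5}\le W\le N^A$ and, where stated, over configurations of \emph{polynomial
mass} $|\xi|\le N^A$, for any fixed $A$. A quantity is \emph{negligible} if it
is $O(N^{-A})$ for every $A$, and ``w.h.p.''\ means outside an event of
negligible probability. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every
$a>0$ we have $|X|\le N^aY$ w.h.p. These notions do not change when $N$ is
replaced by a number between $\sqrt N$ and $N$. We put
\[
\zeta=\tfrac12\ \ (d=1),\qquad\zeta=\tfrac14\ \ (d=2),\qquad\zeta=0\ \ (d\ge3).
\]
Then $\gamma=\zeta/(1-\zeta)$ and
$\sum_{i\le k}i^{-(d-1)/2}\le Ck^{2\zeta}\log(2k)$.

Let $q$ be the law of the change in $x'$ when the walk first reaches the next
layer. It has exponential tails and mean $\beta$, and for $d=2$ its variance is
$D/v$. Its support contains $0$ and one of $\pm e_i$ for each $i\ge2$. Hence its
characteristic function satisfies $|\hat q(\theta)|\le e^{-c|\theta|^2}$ on
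$[-\pi,\pi]^{d-1}$. Let $G(y,x)$ be the Green function of the walk and let
$j=x_1-y_1$. The one-dimensional walk and the standard bounds on $q^{*j}$ give
the following, on $\Z^d$ and on the cylinder.
\begin{itemize}
\item[(G1)] The sum of $G(y,x)$ over $y$ in a layer, or over $x$ in a layer,
equals $1/v$ if $j\ge0$ and is at most $Ce^{-c|j|}$ if $j<0$.
\item[(G2)] For $|j|\le3N$ we have $G(y,x)\le C(1+|j|)^{-(d-1)/2}$. If also
$|\tilde x-\tilde y|\ge N^{1/2+a}$ with $a>0$, then $G(y,x)\le Ce^{-N^c}$.
\end{itemize}
We write $G_V(y,x)\le G(y,x)$ for the expected number of visits to $x$ up to and
including the exit time from $V$. For a function $f$ we put
$G_Vf(x)=\sum_yf(y)G_V(y,x)$.

\paragraph{Diaconis--Fulton representation}
We use the representation of \cite{RS} in a form that counts only jumps. Each
site $x$ carries \emph{arrows} $(\mathsf a^{x,j})_{j\ge1}$ with law $p$ and
\emph{marks} $(\mathsf s^{x,j})_{j\ge0}$, which are Bernoulli with parameter
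$\lambda/(1+\lambda)$. All these variables are independent. The arrows are the
jump instructions at $x$, and $\mathsf s^{x,j}=1$ records a sleep instruction
between jump instructions $j$ and $j+1$.

Fix a domain $V$, which is either finite or equal to $V_N$, and a \emph{sleeping
set} $U\subset V$. To topple $x\in V$ is to move one particle along the next
unused arrow at $x$. To topple $x\notin V$ is to delete one particle from $x$.
Let $\xi$ be a finite configuration of active particles in $V$, and let $\xi_u$
denote the particle numbers after each site $x$ has been toppled $u(x)$ times.
The site $x$ is \emph{stable} if
\[
\xi_u(x)\le\mathsf s^{x,u(x)}\one_U(x).
\]
Otherwise toppling $x$ is \emph{legal}.

\paragraph{Properties}
Almost surely all maximal legal sequences are finite and have the same odometer
$u[\xi,U,V]$. It is the smallest odometer that makes every site stable. These
are the Abelian property and the least action principle \cite{RS,Rolla}. We
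write $S[\xi,U,V]$ for the final configuration, and we omit arguments that are
clear from the context. On $V$ we have $M_V=u[\eta\one_V,V,V]$. Outside $V$, the
function $u[\xi,U,V]$ counts the particles that exit.

The odometer increases with $\xi$ and with the domain. For any two sleeping
sets,
\begin{equation}\label{eq:switch}
u[\xi,U',V]\le u[\xi+\one_{U\setminus U'},U,V].
\end{equation}
Indeed, the odometer on the right makes every site stable for the problem on the
left.

\begin{lemma}\label{lem:extra}
Let $w=u[\xi',\emptyset,V]$. Then $u[\xi+\xi',U,V]\le w+u'$, where $u'$ has the
law of $u[\xi,U,V]$. Consequently $\E u[\xi]\le G_V\xi$ and
$\Pp\big(u[\xi+\xi'](x)\ne u[\xi](x)\big)\le G_V\xi'(x)$.
\end{lemma}
\begin{proof}
The odometer $w$ moves the particles of $\xi'$ out of $V$ along independent
walks, so $\E w=G_V\xi'$. The stacks shifted by $w$ again have the original law.
Let $u'$ stabilize $\xi$ with these stacks. Then $w+u'$ makes every site stable
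for $\xi+\xi'$. The consequences follow by taking expectations and using
monotonicity.
\end{proof}

We will often use the following consequence of (G1) and Markov's inequality.
\begin{equation}\label{eq:crude}
\parbox{0.85\textwidth}{If $\xi$ has polynomial mass and lies in
$V_N\cap\{x_1\ge-N\}$, then w.h.p.\ there are at most $e^{\log^2N}$ topplings,
and no particle gets $\frac15\log^2N$ layers behind the support of $\xi$.}
\end{equation}

\begin{lemma}[Locality]\label{lem:local}
\textup{(i)} Let $\cT\subset V$ be finite. If each $y\in\cT$ receives at most
$f(y)$ particles from $V\setminus\cT$, then
$u[\xi,U,V]\le u[\xi\one_\cT+f,U\cap\cT,\cT]$ on $\cT$.

\textup{(ii)} Let $\xi$ have polynomial mass and lie in $\Lambda_N$. Let
$\cT=\{|x_1|\le N,\ |\tilde x-\tilde y|\le r\}$ with $N^{1/2+a}\le r\le W/3$.
Then w.h.p.\ $u[\xi,U,V_N]=u[\xi\one_\cT,U\cap\cT,\cT]$ at all $x\in\cT$ with
$|\tilde x-\tilde y|\le r/2$.
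\end{lemma}
\begin{proof}
For (i), the topplings in $\cT$ of a legal sequence for the first problem are
legal for the second. For (ii), let $f=\lceil e^{\log^2N}\rceil$ on the lateral
boundary of $\cT$ and $f=0$ elsewhere. By \eqref{eq:crude}, the hypothesis of
(i) holds w.h.p. By (G2), $Gf(x)$ is negligible at the sites in question. Now
apply Lemma~\ref{lem:extra} with $\xi'=f$.
\end{proof}

The next lemma is a form of the exact sampling theorem of Levine and Liang
\cite{LL} and of its refinement in \cite{HJJM}. We include the short proof.

\begin{lemma}[Stationary state]\label{lem:stat}
Let $\nu(\xi)$ be the law of $S[\xi,U,V]$. Let $\phi(y)$ be the probability that
$y$ never holds a particle during the stabilization of $\xi$. Then
\[
\|\nu(\xi+\xi')-\nu(\xi)\|_{TV}\le\sum_{y\in U}G_V\xi'(y)\,\phi(y).
\]
In particular, $\nu(\xi)$ is the same for all $\xi\ge\one_U$.
\end{lemma}
\begin{proof}
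We claim that $\nu(\xi+\delta_y)$ and $\sum_zp(z)\nu(\xi+\delta_{y+z})$ are at
distance at most $\one_U(y)\phi(y)$. If $y\notin U$, the extra particle can
legally jump at once. If $y\in U$, perform legal topplings for $\xi$ until $y$
holds a particle of $\xi$. These topplings are legal in both systems and do not
use the stacks at $y$. If that moment comes, the extra particle can legally jump
from $y$. The first system then coincides with the second, up to a shift of the
stacks at $y$. This proves the claim.

Summing the claim along the walk of the extra particle until it exits gives the
lemma for $\xi'=\delta_y$. In general, add the particles one at a time and note
that $\phi$ can only decrease.
\end{proof}

\subsection{Linearization}
On $V_N$ we write $G_N=G_{V_N}$, and $\|f\|$ denotes the maximum of $|f|$ over
the layers $-N,\dots,N+1$. In the next lemma the error depends on the difference
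of two odometers and not on their size.

\begin{lemma}\label{lem:lin}
Let $\xi_1,\xi_2$ have polynomial mass and lie in $V_N\cap\{x_1\ge-N/2\}$. Let
$u_i=u[\xi_i,U_i,V_N]$ and $S_i=S[\xi_i,U_i,V_N]$ be built from the same stacks.
Put $F=G_N(\xi_2-S_2-\xi_1+S_1)$. Then
\[
\|u_2-u_1-F\|\prec1+\|F\|^{1/2}.
\]
\end{lemma}
\begin{proof}
Fix $x$ and write $\Gamma=G_N(\cdot,x)$. To a jump from $y$ to $z$ attach the
number $\Gamma(z)-\Gamma(y)+\one\{y=x\}$. It is bounded, and it has mean zero
given $y$. Summing over the topplings of $u_i$ gives
$u_i(x)-G_N(\xi_i-S_i)(x)$; deletions contribute zero. Hence $(u_2-u_1-F)(x)$ is
the sum over the arrows used only by $u_2$, minus the sum over the arrows used
only by $u_1$.

Condition on the marks, run the first stabilization, and then run the second.
The arrows newly revealed in the second run are fresh, so the first sum is a
martingale. By symmetry, so is the second, for the opposite order.

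Let $\mathrm v(y)$ be the variance of the number attached to a jump from $y$.
The transition kernel has column sums at most one, and the mean of $\Gamma(z)$
is $\Gamma(y)-\one\{y=x\}$. Therefore, by (G1),
\[
\sum_{y_1\ge-N}\mathrm v(y)\le\sum_{y_1\ge-N-1}\Gamma(y)^2
-\sum_{y_1\ge-N}\big(\Gamma(y)-\one\{y=x\}\big)^2\le C .
\]
Put $\Delta=\|u_2-u_1\|$. By \eqref{eq:crude}, w.h.p.\ both predictable
quadratic variations are at most $C\Delta$, and $\Delta\le e^{\log^2N}$. Apply
Freedman's inequality, with a union bound over $x$ and over dyadic values of the
quadratic variation. For each $a>0$ this gives
$\|u_2-u_1-F\|\le N^a(1+\Delta)^{1/2}$ w.h.p. It follows that
$\Delta\le2\|F\|+CN^{2a}$, and the lemma follows.
\end{proof}

\section{Fluctuations of the stationary state}\label{sec:stat}
In this section we work on the cylinder. For a large power of two $\ell$, let
\[
U_\ell=\{1\le x_1\le\ell-\lceil\log^2\ell\rceil\}.
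\]
The model with domain $V_\ell$ and sleeping set $U_\ell$ is called a
\emph{cell}. The layers of $\Lambda_\ell\setminus U_\ell$ form its
\emph{buffer}. Let $\pi_\ell$ be the law of the final configuration of a cell
started from any $\xi\ge\one_{\Lambda_\ell}$. For $S\sim\pi_\ell$ put
\[
\rho_\ell=\E|S|/|\Lambda_\ell|,\qquad\chi_\ell=\Var|S|/|\Lambda_\ell| .
\]

\begin{theorem}\label{thm:stat}
There is $\rho\in[\lambda/(1+\lambda),1]$ such that
$|\rho_\ell-\rho|\le C\ell^{-1}\log^2\ell$ and, for $S\sim\pi_\ell$,
\begin{equation}\label{eq:fluct}
\|G_\ell(S-\rho\one_{\Lambda_\ell})\|\prec\ell^\zeta .
\end{equation}
If $d\le2$, then $\chi_\ell$ converges to a finite limit $\chi$.
\end{theorem}

We first prove three lemmas.

\begin{lemma}\label{lem:cov}
For each $a>0$, the covariance of $S(y)$ and $S(y')$ under $\pi_\ell$ is
negligible when $|\tilde y-\tilde y'|\ge\ell^{1/2+a}$. The numbers $\rho_\ell$
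and $\chi_\ell$ depend on the width $W$ only by negligible amounts.
\end{lemma}
\begin{proof}
The value $S(y)$ is determined by the arrows and the odometer at $y$ and its
neighbours. By Lemma~\ref{lem:local}(ii), it agrees w.h.p.\ with a function of
the stacks in a tube of radius $\ell^{1/2+a}/3$ around $y$; here we may assume
$a\le1/20$. Disjoint tubes have independent stacks, which gives the first claim.
Two sites at lateral distance at most $\ell^{0.55}$ lie in the inner half of a
tube of radius $3\ell^{0.55}$, and this tube is the same for all
$W\ge\ell^{3/5}$. This gives the second claim.
\end{proof}

Now let $N=k\ell$ with $k\le\ell$, and put
\[
U'=\bigcup_{j=0}^{k-1}(U_\ell+j\ell e_1).
\]
Given $\xi$ in $\Lambda_N$, the \emph{chain of cells} consists of $k$ cells with
independent stacks. Cell $j$ represents the layers $(j-1)\ell+1,\dots,j\ell$. It
starts from the restriction of $\xi$ to these layers, together with the
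particles that exit from cell $j-1$, which are placed on its first layer.

\begin{lemma}\label{lem:chain}
If $\xi$ has polynomial mass, the model $(\xi,U',V_N)$ and the chain of cells
can be coupled so that w.h.p.\ their odometers and final configurations agree on
$U'$.
\end{lemma}
\begin{proof}
Stabilize $V_\ell,V_{2\ell},\dots,V_N$ in turn. When stage $j+1$ begins, the
buffer of cell $j$ is empty, the unused arrows are fresh, and the marks of cell
$j+1$ have not been examined. So this stage is a copy of a cell until some
particle crosses the buffer of cell $j$ backwards. By \eqref{eq:crude} such a
crossing has negligible probability.
\end{proof}

In particular, $S[\xi,U',V_N]$ with $\xi\ge\one_{\Lambda_N}$ is at negligible
total variation distance from $k$ independent samples of $\pi_\ell$.

\begin{lemma}\label{lem:avg}
Let $Y_1,\dots,Y_k$ be independent, centred, stationary fields on
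$(\Z/W\Z)^{d-1}$. Suppose that for all $m$ and all $a>0$ we have
$\|Y_j(z)\|_{L^m}\le C_{m,a}\ell^{\alpha+a}$, and that the covariances are
negligible beyond distance $\ell^{1/2+a}$. Let the weights $w_j$ satisfy
$\sum_z|w_j(z)|\le C$ and $|w_j|\le C(1+|t-j\ell|)^{-(d-1)/2}$ for some $t$.
Then $\sum_j\langle w_j,Y_j\rangle\prec k^\zeta\ell^\alpha$.
\end{lemma}
\begin{proof}
Each term has $L^m$ norm at most $C\ell^{\alpha+a}$. Let $c_j$ be the covariance
function of $Y_j$. If $|t-j\ell|\ge i\ell$ with $i\ge1$, then the variance of
term $j$ is at most
\[
\sum_zw_j(z)^2\sum_r|c_j(r)|\le C\ell^{2\alpha+Ca}\,i^{-(d-1)/2}.
\]
The variances therefore sum to at most $C\ell^{2\alpha+Ca}k^{2\zeta}\log(2k)$.
Apply Rosenthal's inequality with $m$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stat}}
Let $N=k\ell$ be a power of two, let $\xi=\one_{\Lambda_N}$, and let $B$ be the
symmetric difference of $U_N$ and $U'$. The set $B$ consists of at most
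$Ck\log^2N$ layers. By \eqref{eq:switch},
\begin{equation}\label{eq:two}
u[\xi,U']\le u[\xi+\one_B,U_N],\qquad u[\xi,U_N]\le u[\xi+\one_B,U'] .
\end{equation}
By Lemma~\ref{lem:stat}, adding $\one_B$ does not change the law of either final
configuration. Write $S\sim\pi_N$ for the final configuration with sleeping set
$U_N$, and $S'$ for the one with sleeping set $U'$.

\emph{Mean and variance.} Take $k=2$ and $W=\lceil N^{3/5}\rceil$. Summing
\eqref{eq:two} over the exit layer gives $|S|\le|S'|+|B|$ in one coupling and
$|S'|\le|S|+|B|$ in the other. So the quantile functions of $|S|$ and $|S'|$
differ by at most $|B|$, and so do their means and their standard deviations.
Together with Lemmas~\ref{lem:cov} and~\ref{lem:chain}, this gives
\[
|\rho_{2\ell}-\rho_\ell|\le C\ell^{-1}\log^2\ell,\qquad
|\sqrt{\chi_{2\ell}}-\sqrt{\chi_\ell}|\le C\ell^{-1/5}\log^2\ell\quad(d\le2).
\]
Both bounds are summable over powers of two.

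To bound $\rho$ from below we use weak stabilization \cite{ST}. Fix
$x\in U_\ell$ and topple legally for as long as possible, toppling $x$ only when
it holds at least two particles. At the end $x$ holds one particle and its
current mark is fresh. Hence $\Pp(S(x)=1)\ge\lambda/(1+\lambda)$.

\emph{Fluctuations.} Let $\alpha\in[0,1]$ be the smallest exponent such that
\eqref{eq:fluct} holds with $\ell^\alpha$ in place of $\ell^\zeta$. Suppose that
$\alpha>\zeta$. Fix $0<\delta<\min(\alpha,1/2)$ and take
$k=2^{\lfloor\delta\log_2N\rfloor}$.

We first estimate $S'$, which we may treat as $k$ independent samples $S_j$ of
$\pi_\ell$. Let $F_j$ be $S_j-\rho$ on the layers of cell $j$ and zero
elsewhere. Let $Y_j$ be the restriction of $G_{j\ell}F_j$ to layer $j\ell+1$.
The Markov property at the hitting time of that layer gives
\[
G_NF_j(x)=G_{j\ell}F_j(x)\one\{x_1\le j\ell\}
+\sum_zY_j(z)\,G_N\big((j\ell+1,z),x\big).
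\]
The first term is $O_\prec(\ell^\alpha)$. By (G1) it is negligible for all but
two values of $j$. For the second term, note that
$\E Y_j=\ell(\rho_\ell-\rho)=O(\log^2\ell)$. By Lemma~\ref{lem:cov}, (G1) and
(G2), we can apply Lemma~\ref{lem:avg} to $Y_j-\E Y_j$. A union bound over $x$
gives
\[
\|G_N(S'-\rho\one_{\Lambda_N})\|\prec\Psi:=k^\zeta\ell^\alpha+k .
\]

Now apply Lemma~\ref{lem:lin} to the first pair in \eqref{eq:two}. Here
$F=G_N(\one_B+S'-S)$, and $\|G_N\one_B\|\prec k$, so $\|F\|\prec\Psi+N^\alpha$.
The difference of the two odometers is non-negative. Therefore
\[
G_N(S-\rho\one_{\Lambda_N})\le O_\prec(\Psi+N^{\alpha/2})
\]
uniformly in $x$. The second pair in \eqref{eq:two} gives the matching lower
bound. Hence
\[
\alpha\le\max\{(1-\delta)\alpha+\delta\zeta,\ \delta,\ \alpha/2\}<\alpha,
\]
a contradiction.\qed

\section{Critical exponent in every dimension}\label{sec:exp}
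We now compare the odometer with a reflected linear recursion, first on the
cylinder and then on $\Z^d$. Let $N=k\ell$, where $\ell$ is a power of two and
$k\le\ell$, and take $W=N$. Let $\mu=\rho-\eps\ge0$ with $|\eps|\le1$, and let
$0\le h\le N$ be an integer. Put
\[
\xi=\eta\one_{\Lambda_N}+h\one_{\{x_1=1\}},\qquad u^h=u[\xi,V_N,V_N].
\]

Let $(\eta_j,S_j)_{j\le k}$ be independent pairs. In each pair, $\eta_j$ is a
Poisson configuration of density $\mu$ on $\Lambda_\ell$, and $S_j\sim\pi_\ell$
is independent of it. Define
\[
Y_j(z)=G_\ell(\eta_j-S_j)(\ell+1,z),\qquad\bar Y_j=Y_j-\E Y_j .
\]
Rosenthal's inequality and (G2) give
$\|G_\ell(\eta_j-\mu\one_{\Lambda_\ell})\|\prec\ell^\zeta$. With
Theorem~\ref{thm:stat} we obtain
\begin{equation}\label{eq:cell}
\|G_\ell(\eta_j-S_j)\|\prec h_0:=\ell^\zeta+|\eps|\ell,\qquad
\E Y_j=-\eps\ell+O(\log^2\ell).
\end{equation}
Moreover, the fields $\bar Y_j$ satisfy the hypotheses of Lemma~\ref{lem:avg}
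with $\alpha=\zeta$.

Let $\mathsf Q$ denote convolution with $q^{*\ell}$. Define the \emph{free} and
the \emph{reflected} recursion by
\[
X_0=0,\quad X_j=\mathsf QX_{j-1}+\bar Y_j,\qquad
Z_0=h,\quad Z_j=(\mathsf QZ_{j-1}+\bar Y_j-\eps\ell)^+ .
\]
By Lemma~\ref{lem:avg}, $\max_{j,z}|X_j(z)|\prec N^\zeta$. The function
$R_j=Z_j-X_j+\eps\ell j$ satisfies
$R_j=\max(\mathsf QR_{j-1},\eps\ell j-X_j)$. Hence
\begin{equation}\label{eq:stop}
Z_j(z)=\max_{\tau\le j}\mathbf E\big[X_j(z)-X_{j-\tau}(z-\mathsf B_\tau)
-\eps\ell\tau+h\one\{\tau=j\}\big],
\end{equation}
where $\mathsf B$ is a walk with step law $q^{*\ell}$ and $\tau$ ranges over its
stopping times. In particular,
\begin{equation}\label{eq:Zbounds}
Z_j\ge-\eps\ell j-O_\prec(N^\zeta),\qquad\text{and}\qquad
Z_j\prec N^\zeta\ \text{ if }\eps\ge0\text{ and }h\le\eps\ell j .
\end{equation}

For $x=j\ell e_1+x^\circ\in U'$ with $x^\circ\in U_\ell$, put
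\[
\hat Z(x)=\sum_zZ_j(z)\,G_\ell\big((1,z),x^\circ\big).
\]
Up to negligible errors, these weights have total mass $1/v$ and are carried by
sites within lateral distance $\ell^{1/2+a}$ of $x^\circ$, for any $a>0$.

\begin{proposition}\label{prop:comp}
Let $\cE=h_0+k\sqrt h+k^3$ and $a>0$. There is a coupling in which w.h.p.\
$u^h\le\hat Z+N^a\cE$ on $U'$. There is another in which w.h.p.\
$u^h\ge\hat Z-N^a\cE$ on $U'$.
\end{proposition}
\begin{proof}
It suffices to prove the bounds with $CN^{2a}\cE$ in place of $N^a\cE$. By
\eqref{eq:cell}, replacing $\bar Y_j-\eps\ell$ by $Y_j$ in the definition of $Z$
changes $Z$ by $O(k\log^2\ell)$. We make this replacement throughout the proof.

\emph{Step 1: buffers.} By \eqref{eq:switch}, $u^h\le u[\xi,U']$. For the
opposite direction let $U''=\{-\log^2N\le x_1\le N\}$ and $B=U''\setminus U'$.
By \eqref{eq:crude}, $u^h=u[\xi,U'']$ w.h.p. By \eqref{eq:switch} and
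Lemma~\ref{lem:extra},
\[
u[\xi,U']\le u[\xi+\one_B,U'']\le w+u',
\]
where $u'$ has the law of $u[\xi,U'']$ and $w=u[\one_B,\emptyset]$.
Lemma~\ref{lem:lin} gives $\|w\|\prec k$. By Lemma~\ref{lem:chain}, it is now
enough to prove both bounds for the chain of cells. Let $I_j$ be the exit counts
of cell $j$, with $I_0=h$.

\emph{Step 2: one cell.} Let $\kappa$ be a configuration of polynomial mass in
$\Lambda_\ell$, and let $u_\kappa$ be the odometer of a cell started from
$\kappa$. Lemma~\ref{lem:lin} with $\xi_1=0$ gives
\begin{equation}\label{eq:A}
u_\kappa=G_\ell(\kappa-S[\kappa])
+O_\prec\big(1+\|G_\ell(\kappa-S[\kappa])\|^{1/2}\big).
\end{equation}
Next apply Lemma~\ref{lem:extra} with $\xi'=\one_{\Lambda_\ell}$, and apply
Lemma~\ref{lem:lin} to the pair $w$ and $u[\kappa+\one_{\Lambda_\ell}]$. This
couples $u_\kappa$ with a sample $S^*$ of $\pi_\ell$ so that
\begin{equation}\label{eq:B}
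u_\kappa\ge G_\ell(\kappa-S^*)
-O_\prec\big(1+\|G_\ell(\kappa-S^*)\|^{1/2}\big).
\end{equation}
Both estimates include the exit layer. There, an input $I$ on the first layer
contributes $\mathsf QI$ to $G_\ell\kappa$.

\emph{Step 3: upper bound.} Let $h_1=\lceil N^ah_0\rceil$. Raise the input of
every cell to at least $h_1$ at each site of its first layer. This can only
increase the odometers. Call the new exit counts $\bar I_j$, with $\bar I_0=h$.

A constant input $h_1$ has potential between $h_1$ and $h_1/v$ on $U_\ell$. By
\eqref{eq:B} and \eqref{eq:cell}, a cell started from this input and a Poisson
configuration topples every site of $U_\ell$ w.h.p. The same holds for every
larger input. Apply Lemma~\ref{lem:stat} with $\xi'=\one_{\Lambda_\ell}$. It
shows that, given the earlier cells, the Poisson configuration and the final
configuration of cell $j$ are at negligible total variation distance from
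$(\eta_j,S_j)$. So we may identify them with these pairs.

Put $H=8N^{2a}(h+kh_0+k^2)$ and $e=N^a\sqrt H$. If the input of cell $j$ is at
most $H$, then \eqref{eq:A} gives w.h.p.
\[
\bar I_j\le\mathsf Q(\bar I_{j-1}\vee h_1)+Y_j+e .
\]
Also $|Y_j|\le h_1$ w.h.p., and $h+h_1+k(h_1+e)\le H$. By induction, w.h.p.\ all
inputs are at most $H$ and
\[
\bar I_j\vee h_1\le Z_j+h_1+je .
\]
Now use \eqref{eq:A} and \eqref{eq:cell} inside cell $j+1$. Since
$h_1+ke\le CN^{2a}\cE$, the upper bound follows.

\emph{Step 4: lower bound.} By Step 3, $I_j\le H$ for all $j$ w.h.p. Given the
earlier cells and $\eta_j$, sample cell $j$ together with $S_j=S^*$ as in
\eqref{eq:B}. The conditional law of $S_j$ is always $\pi_\ell$, so the pairs
$(\eta_j,S_j)$ have the required joint law. W.h.p.
\[
I_j\ge(\mathsf QI_{j-1}+Y_j-e)^+\qquad\text{for all }j,
\]
and hence $I_j\ge Z_j-je$. Using \eqref{eq:B} inside cell $j+1$ completes the
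proof.
\end{proof}

We now pass to $\Z^d$. Let $\cT=\{1\le x_1\le N,\ |\tilde x|\le N^{3/4}\}$, and
call $x$ \emph{central} if $N/2\le x_1\le3N/4$ and $|\tilde x|\le N^{2/3}$. The
tube $\{|x_1|\le N,\ |\tilde x|\le N^{3/4}\}$ is a subset of both $\Z^d$ and the
cylinder. We use the same stacks and Poisson variables on it in both models.

\begin{lemma}\label{lem:transfer}
W.h.p.\ the following hold at all central sites. First, $M\ge u^0$. Second,
$M_V\le u^h$ for every finite $V$ such that $M_V\le h$ on the outer boundary of
$\cT$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:local}(ii), $u^0$ agrees w.h.p.\ at central sites with the
odometer of $\eta\one_\cT$ in the tube, and this is at most $M$.

For the second claim, let $f=2dh$ on the lateral boundary and the last layer of
$\cT$, and $f=0$ elsewhere. Lemma~\ref{lem:local}(i) and monotonicity give
\[
M_V\le u[\eta\one_\cT+h\one_{\cT\cap\{x_1=1\}}+f,\cT,\cT]\qquad\text{on }\cT .
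\]
At central sites $Gf$ is negligible, by (G1) and (G2). So Lemma~\ref{lem:extra}
allows us to remove $f$ there. What remains is at most $u^h$.
\end{proof}

\begin{proposition}\label{prop:tail}
We have $\mu_c=\rho$. Moreover, for $0<a\le1/10$ and $A>0$ there is a constant
$C$ such that
\[
\Pp\big(M(0)>n^{\zeta+4a/5}\big)\le Cn^{-A}\qquad
\text{whenever }n\ge1\text{ and }\mu\le\rho-n^{\zeta-1+a}.
\]
\end{proposition}
\begin{proof}
Fix a finite set $V$ and let
$\varphi(n)=\sup_x\Pp(M_V(x)>n^{\zeta+4a/5})$. For large $n$, choose
\[
\ell\in[n^{1-a/4},2n^{1-a/4}),\quad k=\lceil n^{a/4}\rceil,\quad
\eps=n^{\zeta-1+a},\quad h=\lfloor n^{(1+a/10)(\zeta+4a/5)}\rfloor .
\]
Then $h\le n^{\zeta+9a/10}\le\eps N/4$ and $\cE\le Cn^{\zeta+3a/4}$. By
Proposition~\ref{prop:comp} and \eqref{eq:Zbounds}, w.h.p.\
$u^h\le n^{\zeta+4a/5}$ at the central sites of $U'$. By monotonicity this also
holds at all densities below $\rho-\eps$. Any site can be translated to a
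central site of $U'$. Hence Lemma~\ref{lem:transfer} gives
\[
\varphi(n)\le n^{d+1}\varphi(n^{1+a/10})+C_An^{-A}
\]
for all large $n$ with $\mu\le\rho-n^{\zeta-1+a}$. The constants do not depend
on $V$ or $\mu$.

Iterate this along $n_i=n^{(1+a/10)^i}$. We have
$\prod_{j<i}n_j^{d+1}\le n_i^{10(d+1)/a}$. Also, for fixed $V$, the function
$\varphi$ decays faster than any power, because $M_V$ has all moments. Since $A$
is arbitrary, we obtain $\varphi(n)\le C_An^{-A}$ uniformly in $V$. Letting
$V\uparrow\Z^d$ proves the tail bound and shows that $\mu_c\ge\rho$.

Now let $\rho<\mu\le\rho+1$, and take $h=0$ and $k\asymp N^{1/4}$. Then
$\cE\le CN^{3/4}$. Proposition~\ref{prop:comp}, \eqref{eq:Zbounds} and
Lemma~\ref{lem:transfer} show that w.h.p.\ $M\ge c(\mu-\rho)N$ at the central
sites of $U'$. By translation invariance, $M(0)=\infty$ almost surely.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exp}}
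Let $\eps=\mu_c-\mu$. Proposition~\ref{prop:tail} applies to all
$n\ge\eps^{-1/(1-\zeta-a)}$, and $a$ can be taken arbitrarily small. Therefore,
with $1/\eps$ as the large parameter,
\begin{equation}\label{eq:apriori}
M(0)\prec\eps^{-\gamma},\qquad\E M(0)^m\le\eps^{-m\gamma-o(1)}
\quad\text{for every }m .
\end{equation}
This is the upper bound. For $d\ge3$ the lower bound holds because $M(0)\ge1$
whenever $\eta(0)\ge2$. For $d\le2$ it follows from
Theorem~\ref{thm:limit}.\qed

\section{Scaling limit in dimensions one and two}\label{sec:limit}
Let $d\le2$ and put $\sigma^2=\mu_c+\chi$. Define $T$ and $L$ as in
Theorem~\ref{thm:limit}, so that $\eps T\asymp T^\zeta$. Choose
\[
\ell\in[T^{0.99},2T^{0.99}),\qquad k=\lceil T^{0.02}\rceil,\qquad
h\in\{0,\lfloor T^{\zeta+0.005}\rfloor\}.
\]
Then $N\asymp T^{1.01}$, $h=o(\eps N)$ and $\cE\le CT^{\zeta-0.002}$.

Translate the origin and the sites $x^i$ so that they are all central and lie in
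$U'$. This is possible because the buffers occupy a vanishing fraction of the
layers. Let $(j_*\ell+1,z_*)$ be a site on the first layer of the cell
containing the translated origin, at bounded lateral distance from it. Extend
$X_j$ periodically in $z$, and define
\[
\cX_\eps(t,y)=\frac{X_j(z)-X_{j_*}(z_*)}{\eps T}\qquad\text{at}\qquad
t=\frac{(j-j_*)\ell}T,\quad y=\frac{z-z_*-\beta(j-j_*)\ell}L .
\]

\begin{lemma}\label{lem:free}
The field $\cX_\eps$ converges to $\cX$ in distribution, locally uniformly. The
variables
\[
K_\eps=\sup_{t,y}\frac{|\cX_\eps(t,y)|}{(1+|t|+y^2)^{2/3}}
\]
have moments of every order that are bounded uniformly in $\eps$.
\end{lemma}
\begin{proof}
An increment $X_j(z)-X_{j'}(z')$ with $j'\le j$ equals
$\sum_i\langle w_i,\bar Y_i\rangle$, where
\[
w_i=q^{*(j-i)\ell}(z-\cdot)\one\{i\le j\}
-q^{*(j'-i)\ell}(z'-\cdot)\one\{i\le j'\}.
\]
The terms are independent, and each has $L^m$ norm at most
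$C\ell^{\zeta+a}=o(\eps T)$ for small $a$. Let $c(\cdot)$ be the covariance
function of $Y_1$. Since $\sum_zY_1(z)=|\eta_1|-|S_1|$, we have
$\sum_sc(s)=\ell(\mu+\chi_\ell)$, and $\mu+\chi_\ell\to\sigma^2$.

For $d=1$ the increment has variance $(\mu+\chi_\ell)(j-j')\ell$, and
$\sigma^2T=(\eps T)^2$. For $d=2$, set aside the terms $i=j$ and $i=j'$. For the
others, use the identity
\[
\Var\langle w,\bar Y_1\rangle=\ell(\mu+\chi_\ell)\|w\|_2^2
-\tfrac12\sum_sc(s)\|w(\cdot+s)-w\|_2^2 .
\]
We have $\sum_s|c(s)|s^2\le C\ell^{2+a}$, and the discrete gradient of $q^{*n}$
has squared $\ell^2$ norm at most $Cn^{-3/2}$. So the last terms sum over $i$ to
$O(\ell^{1/2+a})$.

In the main terms we may replace the circle by $\Z$ at negligible cost, choosing
the representative of $z$ for which $b$ below is smallest in absolute value. Put
$\psi(\theta)=e^{-\mathrm i\beta\theta}\hat q(\theta)$, $r=(j-j')\ell$ and
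$b=z-z'-\beta r$.By Parseval's identity,
\[
\ell\sum_{i\ne j,j'}\|w_i\|_2^2=\int_{-\pi}^\pi\Big[\ell\sum_{0<i<j-j'}
|\psi|^{2i\ell}+|e^{-\mathrm i\theta b}\psi^r-1|^2\,\ell\sum_{0<i<j'}
|\psi|^{2i\ell}\Big]\frac{d\theta}{2\pi}.
\]
Here $|\psi|\le e^{-c\theta^2}$ and $\psi=1-D\theta^2/(2v)+O(|\theta|^3)$. The
integrand is therefore at most
\[
C\min(r,\theta^{-2})+C\theta^{-2}\min(1,\theta^2b^2+r^2\theta^4),
\]
and the integral is at most $C(\sqrt r+|b|)$. Now rescale $\theta$ by $L$ and
use $\sigma^2T/L=(\eps T)^2$. Dominated convergence shows that the variances of
the increments of $\cX_\eps$ converge to those of $\cX$.

In both dimensions, polarization and Lyapunov's central limit theorem give
convergence of the finite-dimensional distributions. Rosenthal's inequality
gives, for every $m$,
\[
\|\cX_\eps(t,y)-\cX_\eps(t',y')\|_{L^m}\le
C_m\big(|t-t'|^\zeta+|y-y'|^{1/2}+T^{-0.001}\big).
\]
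Choose a subgrid on which the last term is dominated by the other two, with mesh
a small negative power of $T$, and apply Kolmogorov's chaining argument there.
The oscillations within its cells tend to zero in every $L^m$, by a union bound
over polynomially many points. This gives asymptotic equicontinuity. The same
argument on dyadic parabolic boxes, together with $\zeta<2/3$, gives the bound
on $K_\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
Let $(j,z)$ have rescaled coordinates $(t,y)$ in a compact set. Then
\eqref{eq:stop} becomes
\[
\frac{Z_j(z)}{\eps T}=\max_{\tau\le\bar\tau}\mathbf E\big[\cX_\eps(t,y)
-\cX_\eps(t-\tau,y+\mathcal B^\eps_\tau)-\tau+h'\one\{\tau=\bar\tau\}\big].
\]
Here $\bar\tau=j\ell/T\to\infty$ and $h'=h/(\eps T)=o(\bar\tau)$. The walk
$\mathcal B^\eps$ is a martingale with
$\mathbf E(\mathcal B^\eps_\tau)^2=\mathbf E\tau$, and it converges to
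$\mathcal B$. For $d=1$ it is absent.

By Jensen's inequality, the expected payoff of $\tau$ is at most
$CK_\eps(1+2\mathbf E\tau)^{2/3}-\mathbf E\tau/2$. The payoff of $\tau=0$ is
zero. So both the value and the mean of an optimal $\tau$ are at most
$C(1+K_\eps)^3$.

Fix $A$ and replace the optimal $\tau$ by $\tau\wedge A$, rounded to the time
grid. For small $\eps$ we have $h'\le\bar\tau-A-1$, so this does not decrease
the term $-\tau+h'\one\{\tau=\bar\tau\}$. By H\"older's and Markov's
inequalities, the expected payoff drops by at most
\[
CK_\eps(1+\mathbf E\tau)^{2/3}\,\mathbf P(\tau>A)^{1/3}
\le C(1+K_\eps)^4A^{-1/3}.
\]
The same truncation applies to nearly optimal times in \eqref{eq:U}.

By Skorokhod's theorem we may assume, along subsequences, that $\cX_\eps\to\cX$
locally uniformly and that $K_\eps$ is bounded. In the problem with horizon $A$,
allow stopping only on a time grid of mesh about $\delta$. The resulting change
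of value tends to zero with $\delta$, uniformly in small $\eps$. This follows
from equicontinuity, since the payoffs grow at most like $|y|^{4/3}$ and are
therefore uniformly integrable. For fixed $\delta$ the value is given by
finitely many steps of backward induction, and each step converges by the
central limit theorem. Letting $\delta\to0$ and then $A\to\infty$ shows that
$Z/(\eps T)\to\cU$ locally uniformly, for both choices of $h$.

Since $\ell^{1/2+a}=o(L)$ for small $a$, the vector
$(v\hat Z(x^i)/(\eps T))_i$ converges in law to $(\cU(t_i,y_i))_i$. By
Proposition~\ref{prop:comp}, the vectors $(vu^0(x^i)/(\eps T))_i$ and
$(vu^h(x^i)/(\eps T))_i$ are bounded w.h.p., from below and from above
respectively, by vectors with this limit. Now take
$h=\lfloor T^{\zeta+0.005}\rfloor$. By \eqref{eq:apriori}, $M\le h$ on the outer
boundary of $\cT$ w.h.p. So Lemma~\ref{lem:transfer} gives $u^0\le M\le u^h$ at
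the sites $x^i$ w.h.p. This proves convergence in distribution.

The upper bound $C(1+K_\eps)^3$ has bounded moments, and by \eqref{eq:apriori}
negligible events do not contribute to the moments of $M$. Hence all moments
converge. It remains to identify the one-point laws.

\subsection{The one-point law}\label{sec:airy}
For $d=1$, $\cU(0)$ is the supremum of a Brownian motion with drift $-1$. It is
therefore exponential with mean $1/2$.

For $d=2$, define $\cU_R$ by \eqref{eq:U} with $\tau$ at most the exit time of
$y+\mathcal B$ from $(-R,R)$. Then $\cU_R\uparrow\cU$ as $R\to\infty$. Consider
the equation $\partial_tu=\frac12\partial_y^2u-1+\dot{\mathcal W}$ on $(-R,R)$,
with zero boundary values and reflection at zero. We use two known facts about
it.
\begin{itemize}
\item It has a unique solution. This is the sum of the solution of the linear
equation and the solution of a pathwise parabolic obstacle problem, and the
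latter is Lipschitz in the obstacle for the supremum norm \cite{NP}. The
solution of the obstacle problem is the value of the corresponding optimal
stopping problem. This is classical for smooth obstacles \cite{BL}, and it
extends to continuous ones by the Lipschitz property.
\item The law $\nu_R$ of the Brownian excursion on $[-R,R]$, reweighted by
$\exp(-2\int u)$, is invariant \cite{FO,Zambotti}.
\end{itemize}
Start the equation at time $-A$ from $u_0\sim\nu_R$. By the first fact, $u(0,0)$
is given by the formula for $\cU_R(0,0)$ with $\tau\le A$ and with the extra
reward $u_0(\mathcal B_A)$ on $\{\tau=A\}$. The expected extra reward is at most
$\max u_0$ times the probability that $\mathcal B$ stays in $(-R,R)$ up to time
$A$. Letting $A\to\infty$ shows that $\cU_R$ is the stationary solution. In
particular, $\cU_R(0,0)$ has the law of the midpoint value under $\nu_R$.

By the Feynman--Kac formula, this law has density proportional to
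\[
\Big(\sum_{i\ge1}e^{-E_iR}\phi_i'(0)\phi_i(u)\Big)^2 .
\]
Here $(E_i,\phi_i)$ are the normalized Dirichlet eigenpairs of
$-\frac12\partial_u^2+2u$ on $(0,\infty)$. As $R\to\infty$ the first term
dominates in $L^2$, and $\phi_1(u)$ is proportional to $\Ai(4^{1/3}u-\omega)$.
Finally, $\int_{-\omega}^\infty\Ai^2=\Ai'(-\omega)^2$. This completes the proof
of Theorem~\ref{thm:limit}.\qed

\section{Avalanches for oriented walks}\label{sec:av}
Let $d=2$ and $p(e_1)+p(e_2)=1$. Topple the diagonals $\{x_1+x_2=n\}$ in order.
A site that receives an active particle ends up with a sleeping particle exactly
when one fresh mark equals $1$. In particular, the stationary state is the
product measure described in the introduction.

Let $m_n(y)$ be the number of particles of the avalanche that arrive at
$(n-y,y)$, so that $m_0=\delta_0$. Let $u_n(y)$ be the number that leave this
site. On the support of $m_n$, the differences $u_n(y)-m_n(y)$ are conditionally
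independent, and each is the difference of two independent Bernoulli variables
with parameter $\lambda/(1+\lambda)$. Call their variance $c_0$. Put
$\mathsf N_n=\sum_ym_n(y)$, and let $\mathsf A_n\le\mathsf N_n$ be the size of
the support of $m_n$. Then $\mathsf N_n$ is a martingale with
\begin{equation}\label{eq:qv}
\E\big[(\mathsf N_{n+1}-\mathsf N_n)^2\mid m_n\big]=c_0\mathsf A_n,\qquad
\mathsf N_{n+1}\le2\mathsf N_n .
\end{equation}
Moreover, $\{\mathcal D\ge n\}=\{\mathsf N_n>0\}$ and
$\mathcal N=\sum_{n\ge1}\mathsf N_n$.

\begin{lemma}\label{lem:exit}
Let $K\ge1$ and start from any $m_0$ with $K\le\mathsf N_0<2K$. The exit time
$\theta$ of $\mathsf N_n$ from $[K/2,4K)$ satisfies $\E\theta\le CK^{4/3}$.
\end{lemma}
\begin{proof}
By \eqref{eq:qv}, $\E\theta\le\E\sum_{n<\theta}\mathsf A_n\le CK^2$. Let
$\kappa$ be the law of the difference of two independent increments of the
coordinate $y$. Let $R=\lceil K^{4/3}\rceil$ and $g=\sum_{0\le i<R}\kappa^{*i}$.
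Then
\[
0\le g\le C\sqrt R,\qquad g-\kappa*g=\delta_0-\kappa^{*R},\qquad
\kappa^{*R}\le C/\sqrt R .
\]
Define the energy $\Phi(m)=\sum_{y,y'}m(y)m(y')g(y-y')$. The two halves of a
step give
\begin{align*}
\E[\Phi(u_n)\mid m_n]&=\Phi(m_n)+c_0g(0)\mathsf A_n,\\
\E[\Phi(m_{n+1})\mid u_n]&\le\Phi(u_n)-\sum_yu_n(y)^2
+CR^{-1/2}\mathsf N_{n+1}^2+\mathsf N_{n+1}.
\end{align*}
The last term comes from pairing each particle with itself. By Jensen's and the
Cauchy--Schwarz inequalities,
$\E[\sum_yu_n(y)^2\mid m_n]\ge\mathsf N_n^2/\mathsf A_n$. Summing up to time
$\theta$ and using $\Phi\ge0$, we obtain
\[
K^2\,\E\sum_{n<\theta}\mathsf A_n^{-1}\le CK^{8/3}+CK^{4/3}\,\E\theta .
\]
By Cauchy--Schwarz again, the left side is at least
$K^2(\E\theta)^2/\E\sum_{n<\theta}\mathsf A_n\ge c(\E\theta)^2$. The lemma
follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:av}}
\emph{Upper bounds.} Fix $K\ge1$. An \emph{episode} begins when $\mathsf N_n$ is
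in $[K,2K)$ and ends when it leaves $[K/2,4K)$. By the maximal inequality, a
first episode occurs with probability at most $1/K$. With probability at least
$1/4$, a given episode ends below $K/2$ and the martingale never reaches $K$
again. So, by Lemma~\ref{lem:exit}, the expected time spent in $[K,2K)$ is at
most $CK^{1/3}$. Summing over dyadic scales gives the same bound for the time
spent in $[1,K)$. Hence
\[
\Pp(\mathsf N_n>0)\le K^{-1}+CK^{1/3}/n ,
\]
and $K=n^{3/4}$ gives $\Pp(\mathcal D\ge n)\le Cn^{-3/4}$. Since
$\E\mathsf N_i=1$, we also have
$\Pp(\mathcal N\ge t)\le\Pp(\mathsf N_n>0)+n/t$. Taking
$n=\lceil t^{4/7}\rceil$ gives $\Pp(\mathcal N\ge t)\le Ct^{-3/7}$.

\emph{Lower bounds.} The function $\E m_i$ is a binomial distribution. Outside a
window of length $C\sqrt{i\log i}$ it has mass at most $1/i$. Thus, for
$i\ge2$,
\[
\E\mathsf A_i\le C\sqrt{i\log i}\;\Pp(\mathsf N_i>0)+1/i
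\le Ci^{-1/4}\sqrt{\log i}.
\]
By \eqref{eq:qv}, $\E\mathsf N_n^2\le Cn^{3/4}\sqrt{\log n}$. The bound for
$\mathcal D$ now follows from $\Pp(\mathsf N_n>0)\ge1/\E\mathsf N_n^2$.

For $\mathcal N$, let $\Sigma=\sum_{i=1}^n\mathsf N_i$. Then $\E\Sigma=n$ and
$\E\Sigma^2\le n^2\E\mathsf N_n^2$. By the upper bound,
\[
\E[\Sigma;\Sigma\le t]\le\E\min(\mathcal N,t)\le C_1t^{4/7}.
\]
Take $n=\lceil2C_1t^{4/7}\rceil$, so that $\E[\Sigma;\Sigma>t]\ge n/2$. The
Cauchy--Schwarz inequality then gives
\[
\Pp(\mathcal N>t)\ge\Pp(\Sigma>t)\ge\frac1{4\,\E\mathsf N_n^2}
\ge\frac{c\,t^{-3/7}}{\sqrt{\log t}} .
\]
This completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{AFG} A. Asselah, N. Forien, A. Gaudilli\`ere: \textit{The critical
density for activated random walks is always less than 1.} Ann. Probab. 52
(2024).
\bibitem{BL} A. Bensoussan, J.-L. Lions: \textit{Applications of Variational
Inequalities in Stochastic Control.} North-Holland (1982).
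\bibitem{BPS} A. Bou-Rabee, Y. Peres, E. Sava-Huss: \textit{Divisible sandpiles
via random walks in random scenery.} arXiv:2604.13968 (2026).
\bibitem{CR} M. Cabezas, L. T. Rolla: \textit{Avalanches in critical activated
random walks.} arXiv:2008.05783 (2020).
\bibitem{CRS} M. Cabezas, L. T. Rolla, V. Sidoravicius: \textit{Non-equilibrium
phase transitions: activated random walks at criticality.} J. Stat. Phys. 155
(2014).
\bibitem{DRS} R. Dickman, L. T. Rolla, V. Sidoravicius: \textit{Activated random
walkers: facts, conjectures and challenges.} J. Stat. Phys. 138 (2010).
\bibitem{FS} P. L. Ferrari, H. Spohn: \textit{Constrained Brownian motion:
fluctuations away from circular and parabolic barriers.} Ann. Probab. 33 (2005).
\bibitem{Forien} N. Forien: \textit{A new proof of superadditivity and of the
density conjecture for activated random walks on the line.} arXiv:2502.02579
(2025).
\bibitem{FO} T. Funaki, S. Olla: \textit{Fluctuations for $\nabla\phi$ interface
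model on a wall.} Stochastic Process. Appl. 94 (2001).
\bibitem{HJJ} C. Hoffman, T. Johnson, M. Junge: \textit{The density conjecture
for activated random walk.} arXiv:2406.01731 (2024).
\bibitem{HJJM} C. Hoffman, T. Johnson, M. Junge, J. Meisel: \textit{Cutoff for
activated random walk.} arXiv:2501.17938 (2025).
\bibitem{HRR} C. Hoffman, J. Richey, L. T. Rolla: \textit{Active phase for
activated random walk on $\Z$.} Comm. Math. Phys. 399 (2023).
\bibitem{JJM} T. Johnson, M. Junge, J. Meisel: \textit{Stationary activated
random walk: regularity, heavy tails, and remixing.} arXiv:2609.31843 (2026).
\bibitem{KMT} M. Kloster, S. Maslov, C. Tang: \textit{Exact solution of a
stochastic directed sandpile model.} Phys. Rev. E 63 (2001).
\bibitem{LL} L. Levine, F. Liang: \textit{Exact sampling and fast mixing of
activated random walk.} Electron. J. Probab. 29 (2024).
\bibitem{NP} D. Nualart, \'E. Pardoux: \textit{White noise driven quasilinear
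SPDEs with reflection.} Probab. Theory Related Fields 93 (1992).
\bibitem{PB} M. Paczuski, K. E. Bassler: \textit{Theoretical results for
sandpile models of self-organized criticality with multiple topplings.} Phys.
Rev. E 62 (2000).
\bibitem{Rolla} L. T. Rolla: \textit{Activated random walks on $\Z^d$.} Probab.
Surv. 17 (2020).
\bibitem{RS} L. T. Rolla, V. Sidoravicius: \textit{Absorbing-state phase
transition for driven-dissipative stochastic dynamics on $\Z$.} Invent. Math.
188 (2012).
\bibitem{RT} L. T. Rolla, L. Tournier: \textit{Non-fixation for biased activated
random walks.} Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).
\bibitem{SiT} V. Sidoravicius, A. Teixeira: \textit{Absorbing-state transition
for stochastic sandpiles and activated random walks.} Electron. J. Probab. 22
(2017).
\bibitem{ST} A. Stauffer, L. Taggi: \textit{Critical density of activated random
walks on transitive graphs.} Ann. Probab. 46 (2018).
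\bibitem{T16} L. Taggi: \textit{Absorbing-state phase transition in biased
activated random walk.} Electron. J. Probab. 21 (2016).
\bibitem{T19} L. Taggi: \textit{Active phase for activated random walks on
$\Z^d$, $d\ge3$, with density less than one and arbitrary sleeping rate.} Ann.
Inst. Henri Poincar\'e Probab. Stat. 55 (2019).
\bibitem{Zambotti} L. Zambotti: \textit{A reflected stochastic heat equation as
symmetric dynamics with respect to the 3-d Bessel bridge.} J. Funct. Anal. 180
(2001).
\end{thebibliography}
\end{document}
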